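\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,tikz-cd}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{propn}{Proposition}[subsection]
\newtheorem{lemma}[propn]{Lemma}
\newtheorem{cor}[propn]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[propn]{Definition}
\newtheorem{notation}[propn]{Notation}
\newtheorem{construction}[propn]{Construction}
\newtheorem{remark}[propn]{Remark}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Feq}{\mathbb{F}^{\simeq}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
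\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Env}{Env}
\DeclareMathOperator{\TQ}{TQ}
\DeclareMathOperator{\Br}{Bar}
\DeclareMathOperator{\coEnd}{coEnd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Com}{Com}
\DeclareMathOperator{\cofib}{cofib}

\title{Koszul Self-Duality via Symmetric Sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every reduced $\infty$-operad with the homology of the little $n$-disks operad is Koszul self-dual, in a canonical way. In particular, the self-duality of $E_n$ in spectra, which was known $O(n)$-equivariantly, holds equivariantly for the full automorphism group of $E_n$. The proof treats an operad as an associative algebra in symmetric sequences and uses no geometry. We also show that, over any field, every reduced coherent $\infty$-operad has the homology of some $E_n$.
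\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Koszul duality assigns to an operad $P$ a second operad $K(P)$, the dual of its bar construction. The little disks operads $E_n$ are their own Koszul duals, up to a shift. This was proved for their homology by Getzler and Jones \cite{GJ}, for their integral chains by Fresse \cite{FrEn}, and for their suspension spectra by Ching and Salvatore \cite{CS}.

The equivalence of Ching and Salvatore is built from Euclidean geometry, and it is equivariant for the orthogonal group $O(n)$. However, $E_n$ has many more symmetries. The group $\mathrm{Top}(n)$ of homeomorphisms of $\mathbb{R}^n$ acts on it \cite[\S 5.4.2]{HA}, and Grothendieck--Teichm\"uller groups act on its completions \cite{FrGT,BH}. This raises the question of whether self-duality is intrinsic to the operad, so that all automorphisms respect it. To our knowledge this has remained open in spectra, even for $\mathrm{Top}(n)$. We answer it here, and we show that self-duality is already forced by the homology of the operad.

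Call a one-coloured $\infty$-operad $\cO$ \emph{reduced} if $\cO(0)$ and $\cO(1)$ are contractible. Fix a connective commutative ring spectrum $R$. We write $P$ for the non-unital operad in $R$-modules with $P(j)=R\otimes\cO(j)$ for $j\geq 1$, and we set
\[ S:=\cofib\bigl(R\otimes \cO(2)\to R\bigr). \]
For $2\leq n<\infty$, we say that a reduced $\cO$ is an \emph{$R$-homology $n$-disks operad} if
\begin{itemize}
\item every $P(j)$ is a perfect $R$-module, and
\item for every residue field $k$ of $\pi_0R$, the non-unital operads $H_*(\cO;k)$ and $H_*(E_n;k)$ are isomorphic.
\end{itemize}
Then $S$ is invertible. We write $s_S$ for operadic suspension by $S$, so that $(s_SQ)(j)=\Hom(S,S^{\otimes j})\otimes Q(j)$.

\begin{thmA}
For every $R$-homology $n$-disks operad $\cO$ there is an equivalence of operads in $R$-modules
\[ \phi\colon P\xrightarrow{\ \sim\ } s_SK(P). \]
It is natural on the $\infty$-groupoid of all such $\cO$.
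\end{thmA}

\begin{corB}
For $2\le n<\infty$ there is an $\Aut(E_n)$-equivariant equivalence of non-unital operads in spectra
\[ K(\Sigma^\infty_+E_n)\simeq s_{S^n}^{-1}\,\Sigma^\infty_+E_n, \]
where $\Aut(E_n)$ acts on $S^n$ as the unreduced suspension of $E_n(2)$. In particular, it is $\mathrm{Top}(n)$-equivariant. With coefficients in $\mathbb{Q}$ or $\mathbb{F}_p$, the same holds for all automorphisms of the rationalization or the $p$-completion of $E_n$, respectively.
\end{corB}

The hypothesis of Theorem A still mentions $E_n$. Our second result derives it from a condition that does not. Lurie introduced \emph{coherent} $\infty$-operads as a class for which modules over an algebra have a tensor product \cite[\S\S 3.3--3.4]{HA}, and the little disks are the basic examples. Homologically there are no other reduced ones:

\begin{thmC}
Let $\cO$ be a reduced coherent $\infty$-operad and $k$ a field. Then $H_*(\cO;k)\cong H_*(E_n;k)$ as operads for some $0\leq n\leq\infty$.

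Suppose moreover that $\cO(2)$ is connected and has finitely generated total integral homology. Then either all $\cO(j)$ are acyclic, or Theorem A applies to $\cO$ with $R$ the sphere spectrum.
\end{thmC}

We do not compare $\phi$ with the particular equivalence constructed in \cite{CS}. We also do not claim that the operads in Theorem C are equivalent to $E_n$; for the rational version of that question see \cite{FW}.

\subsection{Overview of Results}

Our starting point is Haugseng's description of $\infty$-operads as associative algebras for a composition product, which he constructs by Day convolution over levelled forests \cite{Hau}. In this description algebras are left $P$-modules. Their homology is a relative composition product, computed by a simplicial object indexed by chains of partitions. Moreover, $P$ itself is a universal algebra in right $P$-modules. We use this in three steps:
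\begin{itemize}
\item In \S\ref{sec:tensor} we compute the homology of the tensor product of two free algebras. It has just three cells. It follows that every augmented $\cO$-algebra has a dual $\cO$-algebra, defined by a universal property.
\item In \S\ref{subsec:map} we apply this to the universal algebra. We obtain an $\cO$-coalgebra structure on a shift of the trivial right $P$-module, which is the same thing as an operad map $\phi\colon P\to s_SK(P)$. No choices are made, so $\phi$ is natural.
\item In \S\ref{subsec:two} and \S\ref{subsec:higher} we show that $\phi$ is an equivalence. In arity two this comes from a K\"unneth formula and the symmetry of the duality. The higher arities follow from Koszulness of the Poisson operad.
\end{itemize}
We collect background material in \S\ref{sec:back}, and we prove Theorem C in \S\ref{sec:coh}.

\subsection{Related Work}

\subsubsection*{Geometric Constructions}
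After \cite{CS}, Malin gave a second construction of the self-duality, using Pontryagin--Thom maps \cite{Mal2}. He also extended it to the right modules of framed manifolds \cite{Mal1}. Both arguments use configuration spaces of manifolds.

\subsubsection*{Duality for $E_n$-Algebras}
Koszul duals of $E_n$-algebras were described through pairings and centralizers by Lurie \cite[\S 5.2, \S 5.3.1]{HA}, and we borrow this point of view. For $\cO=E_n$, the pushout square of Proposition~\ref{prop:cells} is a form of the main result of \cite[\S 5.3.3]{HA}, and \S\ref{subsec:cent} recovers known facts about iterated bar constructions. What is new in \S\ref{sec:tensor} is that only the homology of $\cO$ is used. Heuts and Land \cite{HL} also deduce statements about the operads $E_n$ from functors between their algebras. The use of pro-objects to handle coalgebras in \S\ref{subsec:map} follows \cite[Appendix A]{Heu}.

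\subsubsection*{Coherence}
To\"en \cite{To} and Pourcelot \cite{Po} studied coherent operads in connection with brane actions. We are not aware of an earlier classification result. Our proof of Theorem C is modelled on the classical computation of the homology of configuration spaces \cite{Co,Si}.

\section{Background on Symmetric Sequences and Koszul Duality}\label{sec:back}

Here we recall the composition product (\S\ref{subsec:comp}), the description of the Koszul dual by right modules (\S\ref{subsec:right}), and the facts we need about the Poisson operad (\S\ref{subsec:pois}). Until \S\ref{sec:coh}, $\cO$ is an $R$-homology $n$-disks operad.

\subsection{The Composition Product}\label{subsec:comp}

\begin{notation}
Let $\cV$ be the $\infty$-category of $R$-modules. A \emph{residue field} means a residue field of $\pi_0R$. Recall that a perfect $R$-module $M$ is zero if $k\otimes_RM=0$ for all residue fields $k$. It is invertible if all $k\otimes_RM$ are one-dimensional.

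A \emph{tensor category} is a presentably symmetric monoidal $\infty$-category $\cE$ under $\cV$. A \emph{tensor functor} is a colimit-preserving symmetric monoidal functor under $\cV$. We write $\one$ for the unit, $\Hom$ for internal Homs, and $\map$ for mapping $R$-modules.

Let $\Feq$ be the groupoid of finite sets. With Day convolution, $\Fun(\Feq,\cE)$ is obtained from $\cE$ by freely adjoining one object. Likewise $\cV_2:=\Fun(\Feq\times\Feq,\cV)$ is the free tensor category on two objects $v$ and $w$, of arities $(1,0)$ and $(0,1)$.
\end{notation}

The $\infty$-category $\Fun(\Feq,\cV)$ of symmetric sequences also carries the composition product $\circ$, whose associative algebras are the operads in $\cV$ \cite{Hau,Ar}. We write the outer operation first, which is opposite to the order in \cite{Hau}. If $N$ vanishes on the empty set, then
\begin{equation}\label{eq:comp}
(M\circ N)(J)\simeq\bigoplus_{\lambda}M(J/\lambda)\otimes\bigotimes_{B\in J/\lambda}N(B),
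\end{equation}
where $\lambda$ runs over the partitions of $J$. The same formula holds for $N\in\cV_2$. The unit $\II$ is $R$ placed in arity one. Symmetric sequences act on every tensor category, and left $P$-modules are non-unital $\cO$-algebras \cite{Hau2}.

\begin{notation}
An \emph{algebra} is a unital $\cO$-algebra, and $\Alg(\cE)$ is the $\infty$-category of these. It is presentable, and it is symmetric monoidal under the tensor product of $\cE$ \cite[\S 3.2]{HA}. The unit $\one$ is initial, and $\otimes$ preserves sifted colimits. We write $F(V)$ for the free algebra on $V$, with the augmentation that kills $V$.

Taking augmentation ideals $A\mapsto\bar A$ identifies augmented algebras with left $P$-modules. The \emph{homology} of $A$ is
\[ \TQ(A):=\II\circ_P\bar A=|P^{\circ\bullet}\circ\bar A|. \]
This functor preserves colimits, and $\TQ(F(V))\simeq V$. Every algebra, augmented or not, is a sifted colimit of free ones. Tensor functors commute with all these constructions.
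\end{notation}

\begin{lemma}\label{lem:nak}
Let $f\colon A\to B$ be a map of augmented algebras in $\cV_2$ whose augmentation ideals vanish in arity $(0,0)$. If $f$ is an equivalence in total arities less than $m$, then $\cofib(f)\to\cofib(\TQ f)$ is an equivalence in total arity $m$. In particular, $f$ is an equivalence if $\TQ(f)$ is.
\end{lemma}
\begin{proof}
By \eqref{eq:comp}, in total arity $m$ the object $P^{\circ s}\circ\bar A$ is the sum of $\bar A$ and of terms that involve $\bar A$ only in smaller arities. In this arity the cofibre of $P^{\circ\bullet}\circ f$ is therefore constant at $\cofib(f)$. The last claim follows by induction on $m$.
\end{proof}

\subsection{Right Modules and the Koszul Dual}\label{subsec:right}

Let $\Env$ be the symmetric monoidal envelope of the non-unital part of $\cO$. Its objects are finite sets, and its morphisms are surjections with an operation on each fibre. The $\infty$-category of right $P$-modules is
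\[ \cC:=\Fun(\Env^\op,\cV), \]
which is a tensor category under Day convolution. We write $y(a)$ for the module represented by $a\in\Env$, so that $y(1)=P$.

The augmented algebra $U:=\one\oplus P$ in $\cC$ is universal: tensor functors $\cC\to\cE$ correspond to augmented algebras $A$ in $\cE$, with $A$ giving the functor $M\mapsto M\circ_P\bar A$. The forgetful functor $\cC\to\Fun(\Feq,\cV)$ corresponds to the free algebra on the generator. The functor $-\circ_P\II$ corresponds to the trivial algebra on the generator.

The functor $-\circ_P\II$ is left adjoint to the trivial module functor. Since $\II^{\otimes j}$ is the trivial module on the regular representation of $\Sigma_j$, we get
\begin{equation}\label{eq:maps}
\map(M,\II^{\otimes j})\simeq\bigl((M\circ_P\II)(j)\bigr)^\vee .
\end{equation}
We also note that evaluation at $1$ identifies the modules concentrated in arity one with $\cV$, because $\cO(1)$ is contractible.

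For $X\in\cC$ let $\coEnd(X)$ be the non-unital coendomorphism operad, with $\coEnd(X)(j)=\map(X,X^{\otimes j})$. We use the following standard description of the Koszul dual:
\[ K(P)=\coEnd(\II),\qquad s_SK(P)=\coEnd(S\otimes\II). \]
It agrees with the dual of the bar cooperad $\II\circ_P\II$. Indeed, that cooperad coacts on the right module $\II$, so its dual maps to $\coEnd(\II)$, and by \eqref{eq:maps} this map is an equivalence. See \cite{BCN,MT} for this point of view.

\subsection{The Poisson Operad}\label{subsec:pois}

Let $k$ be a field and let $\fp$ be the non-unital operad $H_*(E_n;k)$. We use three classical facts, valid in every characteristic.
\begin{enumerate}
\item[(P1)] The operad $\fp$ is generated by a product $\mu\in\fp(2)_0$ and a bracket $\beta\in\fp(2)_{n-1}$, and $\dim\fp(j)=j!$. The bracket generates a shifted Lie operad $\fl$, and $\fp\cong\Com\circ\fl$ as a right $\fl$-module \cite{Co,Si}.
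\item[(P2)] The simplicial object $\fp^{\circ\bullet}(j)$ has homology only in simplicial degree $j-1$, and this homology has dimension $j!$. That is, $\fp$ is Koszul and self-dual up to a shift \cite{GJ,FrPart,FrEn}.
\item[(P3)] Let $\fg$ be a left $\fl$-module in sequences that vanish on the empty set. Then the homology of $\fl^{\circ\bullet}\circ\fg$ is, up to shifts, the reduced Chevalley--Eilenberg homology of $\fg$. This expresses that the Lie operad is Koszul \cite{FrPart}.
\end{enumerate}

\section{Tensor Products of Algebras}\label{sec:tensor}

In \S\ref{subsec:cells} we find a cell structure on the tensor product of two free algebras. We use it to construct dual algebras in \S\ref{subsec:cent}, and we compute the binary operations on some of these in \S\ref{subsec:kun}.

\subsection{The Cells of a Tensor Product}\label{subsec:cells}

\begin{lemma}\label{lem:three}
The object $\TQ(F(v)\otimes F(w))$ of $\cV_2$ vanishes outside the arities $(1,0)$, $(0,1)$ and $(1,1)$.
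\end{lemma}
\begin{proof}
Let $M$ be the augmentation ideal of $F(v)\otimes F(w)$. In each arity, $P^{\circ\bullet}\circ M$ has perfect terms and only finitely many non-degenerate levels, so its realization is perfect. We may therefore assume that $R$ is a field $k$. By \eqref{eq:comp} and the K\"unneth theorem, the skeletal spectral sequence has as its $E^2$-page the homology of $\fp^{\circ\bullet}\circ H_*M$. It suffices to show that this vanishes outside the three arities.

The operad $\cO$ acts on a tensor product through its diagonal. In $H_*\cO(2)$ the class $\mu$ is grouplike and $\beta$ is primitive, for degree reasons. Inserting the unit into $\beta$ gives zero, again for degree reasons. So the bracket of $v$-elements with $w$-elements vanishes in $H_*M$, and we get a map of $\fl$-modules from the product
\[ \fg:=(\fl\circ v)\times(\fl\circ w) \]
to $H_*M$. By (P1) the induced map $\fp\circ_\fl\fg\cong\Com\circ\fg\to H_*M$ is an isomorphism.

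Now consider the bisimplicial object $\fp^{\circ s}\circ\fp\circ\fl^{\circ t}\circ\fg$. Since $\fp$ is a free right $\fl$-module, extra degeneracies in the $t$-direction reduce it to $\fp^{\circ s}\circ H_*M$. Extra degeneracies in the $s$-direction reduce it to $\fl^{\circ t}\circ\fg$. By (P3) we are left with the reduced Chevalley--Eilenberg homology of $\fg$.

The Chevalley--Eilenberg complex of a product is the tensor product of the complexes of the factors. The homology of a free Lie algebra is the unit plus a shift of the generators. So the reduced homology of $\fg$ consists of shifts of $v$, $w$ and $v\otimes w$.
\end{proof}

In arity $(1,1)$, the map $F(v\oplus w)\to F(v)\otimes F(w)$ is the map $R\otimes\cO(2)\to R$. Its fibre is $S':=\Sigma^{-1}S$. This fibre sequence determines a commutative square of augmented algebras in $\cV_2$. Applying the tensor functor that sends $(v,w)$ to $(V,W)$, we get a square
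\begin{equation}\label{eq:cells}
\begin{tikzcd}
F(S'\otimes V\otimes W)\arrow{r}\arrow{d} & F(V\oplus W)\arrow{d}\\
\one\arrow{r} & F(V)\otimes F(W)
\end{tikzcd}
\end{equation}
in any tensor category $\cE$, natural in $V,W\in\cE$.

\begin{propn}\label{prop:cells}
The square \eqref{eq:cells} is a pushout in $\Alg(\cE)$.
\end{propn}
\begin{proof}
It suffices to treat the universal case $\cV_2$. By Lemma~\ref{lem:nak} we need only check that the square becomes a pushout after applying $\TQ$.

Both vertical maps are equivalences in total arities less than $2$. This settles the arities $(1,0)$ and $(0,1)$. By Lemma~\ref{lem:nak} it also shows that the vertical cofibres in arity $(1,1)$ are unchanged by $\TQ$. The underlying square is a pushout in that arity, by the definition of $S'$. In all other arities the four homologies vanish, by Lemma~\ref{lem:three}.
\end{proof}

\begin{cor}\label{cor:colim}
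For every algebra $A$, the functor $A\otimes-\colon\Alg(\cE)\to\Alg(\cE)_{A/}$ preserves colimits.
\end{cor}
\begin{proof}
It preserves sifted colimits and the initial object. It remains to see that
\[ (A\otimes B)\amalg_A(A\otimes B')\to A\otimes(B\amalg B') \]
is an equivalence. Both sides preserve sifted colimits in $(A,B,B')$, so we may assume that all three algebras are free, with $A=F(V)$. By Proposition~\ref{prop:cells}, $A\otimes F(W)$ is the pushout in $\Alg(\cE)_{A/}$ of
\[ A\longleftarrow A\amalg F(S'\otimes V\otimes W)\longrightarrow A\amalg F(W). \]
Each of these three terms preserves coproducts as a functor of $W$.
\end{proof}

\subsection{Dual Algebras}\label{subsec:cent}

\begin{defn}
Let $A$ be an augmented algebra in $\cE$, and let $B$ and $T$ be algebras. A \emph{pairing} is a map $A\otimes B\to T$ together with an identification of its restriction to $A$ with the trivial map $A\to\one\to T$. Equivalently, it is a map to $T$ from
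\[ L_A(B):=\one\amalg_A(A\otimes B). \]
By Corollary~\ref{cor:colim} the functor $L_A$ preserves colimits. It therefore has a right adjoint, which we denote $Z(A,-)$.

The \emph{dual} of $A$ is $D(A):=Z(A,\one)$. It is augmented by $D(A)\to D(\one)=\one$.
\end{defn}

\begin{remark}\label{rmk:sym}
For augmented $A$ and $B$, a map of augmented algebras $B\to D(A)$ is a map $A\otimes B\to\one$ whose restrictions to $A$ and to $B$ are identified with the augmentations. This is symmetric in $A$ and $B$. So there is a natural equivalence between augmented maps $B\to D(A)$ and augmented maps $A\to D(B)$, and it preserves the trivial map.
\end{remark}

\begin{propn}\label{prop:bar}
Set $\Br(A):=\one\oplus(S\otimes\TQ(A))$. There is an equivalence
\[ L_A(F(W))\simeq F(\Br(A)\otimes W), \]
natural in $A$ and $W$ and compatible with tensor functors. Hence the underlying object of $Z(A,T)$ is $\Hom(\Br(A),T)$, naturally in $A$ and $T$.
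\end{propn}
\begin{proof}
It suffices to treat the universal case $A=U$ and $W=w$ in $\Fun(\Feq,\cC)$. Let $N\in\cC$ be the part of $L_U(F(w))$ of arity one in $w$. Its inclusion extends to a map of algebras
\[ F(N\otimes w)\to L_U(F(w)). \]
The forgetful functor $\Fun(\Feq,\cC)\to\cV_2$ is a conservative tensor functor, and it takes $U$ to $F(v)$. By Proposition~\ref{prop:cells}, the algebra $L_{F(v)}(F(w))$ is the pushout of
\[ \one\leftarrow F(S'\otimes v\otimes w)\to F(w). \]
The right-hand map is canonically trivial, since $F(w)$ vanishes in arity $(1,1)$. So this pushout is $F((\one\oplus S\otimes v)\otimes w)$.

It follows that our map is an equivalence, and that the underlying symmetric sequence of $N$ is $\one\oplus S\otimes v$. The maps $\one\to U\to\one$ split off the summand $\one$ in $\cC$. Its complement is concentrated in arity one, so it is canonically $S\otimes\II=S\otimes\TQ(U)$.
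\end{proof}

\begin{remark}\label{rmk:lin}
A pairing $A\otimes B\to T$ thus has a \emph{linearization}
\[ \Br(A)\otimes B\to L_A(F(B))\to L_A(B)\to T. \]
This is a map in $\cE$, and it is adjoint to the underlying map of $B\to Z(A,T)$. Linearization is compatible with tensor functors and with maps of algebras $T\to T'$. In particular, tensor functors commute with $Z(A,-)$ when $\Br(A)$ is dualizable.
\end{remark}

\subsection{A K\"unneth Formula}\label{subsec:kun}

Let $k$ be a residue field, and let $\cG$ be the tensor category of $\mathbb{Z}^2$-graded $k$-modules. We refer to the $\mathbb{Z}^2$-grading as the \emph{weight}, with basis $e_1,e_2$. In $\cG$ the object $S$ becomes $k[n]$.

\begin{lemma}\label{lem:kun}
For $i=1,2$ let $x_i$ be a shift of $k$ placed in weight $\pm e_i$, and let $A_i=F(x_i)$. Then the tensor product of the universal pairings gives an equivalence
\[ D(A_1)\otimes D(A_2)\xrightarrow{\ \sim\ }D(A_1\otimes A_2). \]
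\end{lemma}
\begin{proof}
For an algebra $T$, tensoring the universal pairing $A_1\otimes D(A_1)\to\one$ with $T$ gives a natural map
\[ \theta_T\colon T\otimes D(A_1)\to Z(A_1,T). \]
Comparing universal properties shows that $D(A_1\otimes A_2)\simeq Z(A_1,D(A_2))$. Under this equivalence, the map in the statement is $\theta_T$ for $T=D(A_2)$.

The object $N:=\Br(A_1)$ is dualizable. By Proposition~\ref{prop:bar}, the underlying map of $\theta_T$ is an endomorphism of $T\otimes N^\vee$ that is natural in the algebra $T$. For $T=\one$ it is the identity.

We have $D(A_2)=\one\oplus(S\otimes x_2)^\vee$. Let $e=\mp e_2$ be the weight of the second summand. For a perfect $k$-module $M$ placed in weight $e$, consider the part of $\theta_{F(M)}$ whose second weight is that of $e$. This is an endomorphism $c_M$ of $M\otimes N^\vee$, natural in $M$.

We claim that $c_k$ is the identity. Forget the second weight; this is compatible with $\theta$ by Remark~\ref{rmk:lin}. There is then a map of algebras $F(k)\to\one$ that sends the generator to $1$. Naturality of $\theta$ for this map identifies $c_k$ with $\theta_{\one}$, which proves the claim. Since $c$ is a transformation of exact functors, $c_M$ is an equivalence for every perfect $M$.

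Finally take $M=(S\otimes x_2)^\vee$. The map $F(M)\to D(A_2)$ is an equivalence in the weights $0$ and $e$, and $D(A_2)$ vanishes in all other weights. So $\theta_{D(A_2)}$ is an equivalence.
\end{proof}

Let $v_i$ be $k$ placed in weight $e_i$, and let $T=\one\oplus v_1\oplus v_2$ be the trivial augmented algebra. In weight $-e_i$ the algebra $D(T)$ is a copy of $k[-n]$. We denote this copy, and also a generator of it, by $\xi_i$.

\begin{propn}\label{prop:binary}
The classes $\mu(\xi_1,\xi_2)$ and $\beta(\xi_1,\xi_2)$ in $\pi_*D(T)$ are both non-zero.
\end{propn}
\begin{proof}
The augmented algebra $T$ is the product of the trivial algebras $\one\oplus v_i$. So there is a map $F(v_1)\otimes F(v_2)\to T$ that is the identity on $v_1$ and $v_2$. By Lemma~\ref{lem:kun} it induces a map of algebras
\[ D(T)\to DF(v_1)\otimes DF(v_2), \]
and by Proposition~\ref{prop:bar} this is an equivalence in the weights $-e_1$ and $-e_2$. The product of the two generators is non-zero in the target. Hence $\mu(\xi_1,\xi_2)\neq0$.

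Now suppose that $\beta(\xi_1,\xi_2)=0$. The module $k\otimes_R S'$ is spanned by $\beta$. So Proposition~\ref{prop:cells} gives a map of algebras
\[ B:=F(\xi_1)\otimes F(\xi_2)\to D(T) \]
that is the identity on $\xi_1$ and $\xi_2$. This map is augmented: the cells of $B$ have non-zero weights, so the space of algebra maps $B\to\one$ is contractible. By Remark~\ref{rmk:sym} and Lemma~\ref{lem:kun} we obtain a map of algebras
\[ \psi\colon T\to D(B)\simeq DF(\xi_1)\otimes DF(\xi_2). \]

The composite $F(\xi_i)\to D(T)\to DF(v_i)$ is not the trivial map. By Remark~\ref{rmk:sym}, neither is the corresponding composite
\[ F(v_i)\to T\to D(B)\to DF(\xi_i). \]
So $\psi(v_i)$ is a generator of the one-dimensional weight $e_i$ part of $D(B)$. Then $\mu(\psi(v_1),\psi(v_2))\neq0$. This contradicts $\mu(v_1,v_2)=0$ in $T$.
\end{proof}

\section{Koszul Self-Duality}\label{sec:dual}

In this section we prove Theorem A. We define $\phi$ in \S\ref{subsec:map} and show that it is an equivalence in \S\ref{subsec:two} and \S\ref{subsec:higher}.

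\subsection{The Duality Map}\label{subsec:map}

We would like to dualize the universal algebra $U$. However, $\Hom(-,\one)$ loses information in $\cC$, so we first pass to a tensor category with a better dualizing algebra.

\begin{notation}
Let $\cC_0\subseteq\cC$ be the full subcategory of modules that are perfect in each arity. It is small, stable and closed under $\otimes$, and it contains $\II$ and the compact objects. Set
\[ \cD:=\operatorname{Ind}(\cC_0^\op),\qquad \cE:=\cC\otimes_\cV\cD\simeq\Fun(\Env^\op,\cD). \]
Here $\cD$ is a tensor category by the self-duality of perfect $R$-modules. For $X\in\cC_0$ we write $X^*$ for the corresponding object of $\cD$. The endomorphism operad of $X^*$ is $\coEnd(X)$.

We regard objects of $\cC$ and $\cD$ as objects of $\cE$ through the two canonical tensor functors. The right adjoint of $\cD\to\cE$ is evaluation at $\emptyset$.

Finally, let $H\in\cE$ be the functor $a\mapsto y(a)^*$. It is symmetric monoidal, so it is a commutative algebra for Day convolution \cite{Gl}. In particular it is an $\cO$-algebra.
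\end{notation}

\begin{lemma}\label{lem:H}
For $X\in\cC_0$ there is a natural equivalence $\Hom(X,H)(\emptyset)\simeq X^*$.
\end{lemma}
\begin{proof}
Both sides are exact $R$-linear functors of $X$, and they agree on representables by the definition of $H$. So they agree on compact objects.

A general $X\in\cC_0$ is the colimit of the compact objects that map to it, and the left-hand side takes this colimit to a limit. So does the right-hand side, because $\cC_0^\op\to\cD$ preserves all limits that exist.
\end{proof}

\begin{construction}\label{con:phi}
Evaluation at $\emptyset$ is lax symmetric monoidal, so
\[ \mathbb{D}:=Z(U,H)(\emptyset) \]
is an algebra in $\cD$. It is augmented by the map to $Z(\one,H)(\emptyset)=H(\emptyset)=\one$. By Proposition~\ref{prop:bar} and Lemma~\ref{lem:H}, its underlying object is
\[ \Br(U)^*=\one\oplus(S\otimes\II)^*. \]
Thus $(S\otimes\II)^*$ is a left $P$-module in $\cD$. By the universal property of endomorphism operads \cite{Hau2}, this structure is a map of operads
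\[ \phi\colon P\to\coEnd(S\otimes\II)=s_SK(P). \]
\end{construction}

\begin{remark}\label{rmk:nat}
The map $\phi$ is natural on the $\infty$-groupoid of $R$-homology $n$-disks operads. Indeed, $\Env$, $\cC$, $\cD$, $\cE$, $U$ and $H$ are functors of $\cO$, and $Z(U,H)$ is determined by a universal property. The identification of its underlying object is built from the square \eqref{eq:cells}, which comes from the fibre sequence defining $S'$.

The isomorphisms $H_*(\cO;k)\cong\fp$ were used only to check that certain maps are equivalences. They do not enter the construction.
\end{remark}

By \eqref{eq:maps} each $K(P)(j)$ is perfect, and its formation commutes with base change to a residue field $k$. It therefore remains to show that each $k\otimes_R\phi(j)$ is an isomorphism on homotopy groups. By (P1), (P2) and the skeletal spectral sequence, its source and target both have total dimension $j!$.

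\subsection{Arity Two}\label{subsec:two}

We fix a residue field $k$, and we let $\cG$ and $T$ be as in \S\ref{subsec:kun}.

\begin{lemma}\label{lem:spec}
There is a tensor functor $g\colon\cD\to\cG$ with an equivalence of augmented algebras $g(\mathbb{D})\simeq D(T)$.
\end{lemma}
\begin{proof}
Let $f\colon\cC\to\cG$ be the tensor functor with $f(U)=T$. It is given by
\[ f(X)=(X\circ_P\II)\circ(v_1\oplus v_2). \]
For $X\in\cC_0$ the object $f(X)$ has weights in $\mathbb{N}^2$. In each weight it is bounded below, with finite-dimensional homotopy groups. Duality is symmetric monoidal on such objects. So $X^*\mapsto f(X)^\vee$ extends to a tensor functor $g\colon\cD\to\cG$. Together, $f$ and $g$ determine a tensor functor $u\colon\cE\to\cG$.

We can factor $u$ as
\[ \Fun(\Env^\op,\cD)\xrightarrow{g_*}\Fun(\Env^\op,\cG)\to\cG, \]
where the second functor is the $\cG$-linear extension of $f$. The right adjoint of the second functor takes $\one$ to the lax symmetric monoidal functor $a\mapsto f(y(a))^\vee$, which is $g_*H$. So the counit is a map of commutative algebras $u(H)\to\one$.

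For $X\in\cC_0$, Lemma~\ref{lem:H} gives a map $X\otimes X^*\to H$ in $\cE$. The resulting composite
\[ f(X)\otimes f(X)^\vee=u(X\otimes X^*)\to u(H)\to\one \]
is the evaluation map. This holds for representable $X$ by construction. It follows for all $X$ because $f(-)^\vee$ takes colimits to limits.

Now apply $u$ to the universal pairing $U\otimes\mathbb{D}\to H$ and compose with $u(H)\to\one$. We get a pairing $T\otimes g(\mathbb{D})\to\one$. By Remark~\ref{rmk:lin}, its linearization is the evaluation map for $f(\Br(U))=\Br(T)$. Hence the corresponding map $g(\mathbb{D})\to D(T)$ is an equivalence. It respects the augmentations, since both are obtained by restricting the pairing along the unit of $T$.
\end{proof}

\begin{propn}\label{prop:two}
The map $k\otimes_R\phi(2)$ is an equivalence.
\end{propn}
\begin{proof}
By Lemma~\ref{lem:spec}, the action of $H_*(\cO(2);k)$ on the augmentation ideal of $D(T)$ factors through $k\otimes_R\phi(2)$. By Proposition~\ref{prop:binary}, both $\mu$ and $\beta$ act non-trivially. They lie in different degrees, so our map is injective on homotopy groups. Its source and target both have dimension $2$.
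\end{proof}

\subsection{Higher Arities}\label{subsec:higher}

\begin{lemma}\label{lem:gen}
If $R=k$ is a field, then the operad $\pi_*K(P)$ is generated in arity two.
\end{lemma}
\begin{proof}
Let $j\geq3$, and let $P_{\geq2}$ be the fibre of $P\to\II$ in $\cC$. Set $Y:=P(2)\otimes\II^{\otimes2}$, where $P(2)$ is regarded just as a $k$-module. Then $Y$ is the trivial right module on the $\Sigma_2$-object coinduced from $P(2)$. Projection to arity two, followed by the unit of coinduction, gives a map $q\colon P_{\geq2}\to Y$.

We claim that $(q\circ_P\II)(j)$ is injective on homotopy groups. Let $M$ be a right module concentrated in arities at least $2$. By \eqref{eq:comp}, the non-degenerate part $N_s(M)$ of $(M\circ P^{\circ s})(j)$ is indexed by strict chains of partitions $\lambda_0<\dots<\lambda_s$. Here $\lambda_0$ is discrete and $\lambda_s$ has at least two blocks. So $s\leq j-2$, and the top quotient of the skeletal filtration gives a natural map
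\[ (M\circ_P\II)(j)\to\Sigma^{j-2}N_{j-2}(M). \]

For $M=P_{\geq2}$ this map is injective on homotopy groups. Indeed, $(\fp\circ\fp^{\circ\bullet})(j)$ is acyclic. So the $E^2$-page of the skeletal spectral sequence is the homology of $\fp^{\circ\bullet}(j)$ shifted down by one. By (P2) it is concentrated in $s=j-2$.

Moreover, $N_{j-2}(q)$ is split injective. For $s=j-2$ the partition $\lambda_s$ has exactly two blocks, and on each summand $q$ is the diagonal map indexed by their two orderings. This proves the claim.

Since $\map(P,\II^{\otimes j})=0$, every class in $\pi_*K(P)(j)$ factors through the boundary map $\II\to\Sigma P_{\geq2}$. By the claim and \eqref{eq:maps}, it then factors through $\II\to\Sigma Y$. Now $Y$ is a finite sum of shifts of $\II^{\otimes2}$. So, up to shifts, our class is a sum of composites $\II\to\II^{\otimes2}\to\II^{\otimes j}$.

Finally, $-\circ_P\II$ is symmetric monoidal. By \eqref{eq:maps}, the tensor product of maps therefore gives an equivalence
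\[ \bigoplus_{J_1\amalg J_2=\{1,\dots,j\}}K(P)(J_1)\otimes K(P)(J_2)\simeq\map(\II^{\otimes2},\II^{\otimes j}), \]
where $J_1$ and $J_2$ are non-empty. So our class is a sum of operadic composites of classes of smaller arity, and we conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $k$ be a residue field. On homotopy groups, $k\otimes_R\phi$ is a map of graded operads. It is an isomorphism in arity one, and also in arity two by Proposition~\ref{prop:two}. Its target is an operadic shift of $\pi_*K(k\otimes_RP)$, so it is generated in arity two by Lemma~\ref{lem:gen}. Hence the map is surjective.

Source and target have dimension $j!$ in arity $j$, so the map is an isomorphism. The cofibre of $\phi(j)$ is perfect and vanishes at every residue field, so it is zero. Naturality is Remark~\ref{rmk:nat}.
\end{proof}

\begin{proof}[Proof of Corollary B]
The spaces $E_n(j)$ have the homotopy types of finite complexes, so $E_n$ is a homology $n$-disks operad over the sphere spectrum. Restrict the natural equivalence of Theorem A to the component $B\!\Aut(E_n)$, and desuspend by $S$.

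The rationalization and the $p$-completion of $E_n$ have the same homology as $E_n$ with coefficients in $\mathbb{Q}$ and $\mathbb{F}_p$, respectively \cite{FrGT,BH}. So the same argument applies to them with $R=\mathbb{Q}$ and $R=\mathbb{F}_p$.
\end{proof}

\section{Coherent $\infty$-Operads}\label{sec:coh}

In this section $\cO$ is a reduced coherent $\infty$-operad. We compute its homology additively in \S\ref{subsec:ext}, and we prove Theorem C in \S\ref{subsec:rigid}.

\subsection{Spaces of Extensions}\label{subsec:ext}

\begin{notation}
Let $X:=\cO(2)$, and let $\tau$ be its involution. Inserting the nullary operation gives maps $\cO(J)\to\cO(J')$ for $J'\subseteq J$. For $g\in\cO(J)$, let $\Ext(g)$ be the fibre of $\cO(J\amalg\{*\})\to\cO(J)$ at $g$. In particular $\Ext(\mathrm{id})=X$.

For $j\in J$ there is an \emph{input map} $\iota_j\colon X\to\Ext(g)$, given by $x\mapsto g\circ_jx$. There is also an \emph{output map} $X\to\Ext(g)$, given by $x\mapsto x\circ_1g$. Restriction to the inputs $(j,*)$ gives a map $\pi_j\colon\Ext(g)\to X$. The composite $\pi_j\iota_j$ is the identity, and $\pi_j\iota_{j'}$ is constant for $j'\neq j$. The composite of $\pi_j$ with the output map is the identity.
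\end{notation}

Coherence implies that, for all operations $g$ and $h$, the square
\begin{equation}\label{eq:coh}
\begin{tikzcd}
X\arrow{r}{\text{output}}\arrow{d}[swap]{\iota_j} & \Ext(h)\arrow{d}\\
\Ext(g)\arrow{r} & \Ext(g\circ_jh)
\end{tikzcd}
\end{equation}
is a pushout of spaces. This follows from \cite[Definition 3.3.1.9]{HA}, because for reduced operads Lurie's spaces of extensions are the fibres above \cite{To,Po}. It is the only consequence of coherence that we use. The operads $E_n$ are coherent by \cite[Theorem 5.1.1.1]{HA}.

If $X$ is empty then $\cO(j)$ is empty for all $j\geq2$, and $\cO=E_0$. From now on we assume that $X$ is non-empty. We write $C(Y)$ for the chains on a space $Y$ with coefficients in a commutative ring $k$, and $\tilde C(Y)$ for the fibre of $C(Y)\to k$. We also choose a retraction $C(X)\to\tilde C(X)$.

\begin{lemma}\label{lem:LH}
For $g\in\cO(J)$, the input maps give an equivalence $\bigoplus_{J}\tilde C(X)\simeq\tilde C(\Ext(g))$, with inverse given by the maps $\pi_j$. The restriction maps to $\cO(J)$ and to the pairs $(j,*)$ give an equivalence
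\[ C(\cO(J\amalg\{*\}))\simeq C(\cO(J))\otimes\Bigl(k\oplus\bigoplus_{J}\tilde C(X)\Bigr). \]
\end{lemma}
\begin{proof}
Take $h$ in \eqref{eq:coh} to be the nullary operation, so that $\Ext(h)=\cO(1)$ is contractible. We get a cofibre sequence
\[ \tilde C(X)\xrightarrow{\iota_j}\tilde C(\Ext(g))\to\tilde C(\Ext(g|_{J\setminus j})), \]
whose second map is compatible with the other input maps. Induction on $|J|$ gives the first equivalence. The description of the inverse follows from the formulas for $\pi_j\iota_{j'}$.

The second map is the colimit over $g\in\cO(J)$ of the resulting equivalences $C(\Ext(g))\simeq k\oplus\bigoplus_J\tilde C(X)$.
\end{proof}

\subsection{Rigidity}\label{subsec:rigid}

Now let $k$ be a field, and put $V:=\tilde H_*(X;k)$. Restriction to all pairs of inputs gives a map
\[ \rho\colon H_*(\cO(j))\to\bigotimes_{1\leq a<b\leq j}H_*(X). \]
By Lemma~\ref{lem:LH} and induction on $j$, the map $\rho$ is injective.

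\begin{propn}\label{prop:sphere}
As a coalgebra with involution, $H_*(X)$ is isomorphic to $H_*(E_n(2))$ for some $1\leq n\leq\infty$.
\end{propn}
\begin{proof}
Let $g\in X$ be a point. The diagonal of $X$ factors as the output map $X\to\Ext(g)$ followed by $(\pi_1,\pi_2)$. By Lemma~\ref{lem:LH}, $H_*(\Ext(g))$ is spanned by the images of $\iota_1$ and $\iota_2$. The map $(\pi_1,\pi_2)$ takes these to $X\times\{\tau g\}$ and $\{g\}\times X$. Hence
\begin{equation}\label{eq:diag}
\Delta(H_*X)\subseteq H_*X\otimes[\tau g]+[g]\otimes H_*X.
\end{equation}

Suppose first that $X$ is disconnected. Applying \eqref{eq:diag} to the classes of points shows that $X$ has exactly two components, those of $g$ and $\tau g$. Let $a$ be a class of positive degree in the component of $g$. Then $\Delta a$ contains the term $a\otimes[g]$, so \eqref{eq:diag} forces $a=0$. As $g$ was arbitrary, we are in the case $n=1$.

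Suppose now that $X$ is connected. Then \eqref{eq:diag} says that all elements of $V$ are primitive. If $V=0$ we are in the case $n=\infty$. Otherwise, let $a,b\in V$ be non-zero homogeneous classes, and put $\epsilon=(-1)^{|a||b|}$.

There are three ways to compose an inner operation $y$ with an outer operation $x$ into a ternary operation:
\[ x(1,y(2,3)),\qquad x(y(1,3),2),\qquad x(y(1,2),3). \]
They give maps $\gamma_1,\gamma_2,\gamma_3\colon X\times X\to\cO(3)$, where we list the inner variable first. Their restrictions to the pairs $12$, $13$, $23$ are $(x,x,y)$, $(x,y,\tau x)$ and $(y,x,x)$, respectively.

Write $a_{12}$ for the class $a$ in the factor $12$, and so on. Write cross products as monomials, with the Koszul sign rule. Since $a$ and $b$ are primitive, we have
\begin{align*}
\rho\gamma_1(a\times b)&=a_{23}(b_{12}+b_{13}),\\
\rho\gamma_2(a\times b)&=a_{13}(b_{12}+(\tau b)_{23}),\\
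\rho\gamma_3(b\times a)&=b_{12}(a_{13}+a_{23}).
\end{align*}
So the class $z:=\gamma_1(a\times b)+\gamma_2(a\times b)-\epsilon\gamma_3(b\times a)$ satisfies
\[ \rho(z)=a_{23}b_{13}+a_{13}(\tau b)_{23}\in V_{13}\otimes V_{23}. \]
By Lemma~\ref{lem:LH}, the composite of $\rho$ with the projection that kills $H_*(X)_{12}\otimes V_{13}\otimes V_{23}$ is injective. Hence $z=0$, and therefore
\[ a\otimes\tau b=-\epsilon\,b\otimes a\quad\text{in }V\otimes V. \]
It follows that $b$ is a multiple of $a$. So $V$ is one-dimensional, in some degree $n-1\geq1$. Taking $a=b$ shows that $\tau$ acts on $V$ by $(-1)^n$, as it does for $E_n$.
\end{proof}

\begin{proof}[Proof of Theorem C]
We have already dealt with $X=\emptyset$. If $V=0$, then all $\cO(j)$ are $k$-acyclic by Lemma~\ref{lem:LH}, and we take $n=\infty$.

Otherwise $V$ is one-dimensional by Proposition~\ref{prop:sphere}, and Lemma~\ref{lem:LH} gives $\dim H_*(\cO(j))=j!$. The spaces $X^{\binom{j}{2}}$ form an operad in the homotopy category. In a composite, a pair of inputs gets its coordinate from the inner operation if both inputs belong to it, and from the outer operation otherwise. Restriction to pairs is a map of operads. So $\rho$ embeds $H_*(\cO)$ in a graded operad $\Gamma$ that depends only on the coalgebra with involution $H_*(X)$.

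By Proposition~\ref{prop:sphere}, $H_*(E_n)$ embeds in the same operad $\Gamma$. Its image is the suboperad generated by the operations of arity at most two. This suboperad is contained in the image of $H_*(\cO)$, and both have dimension $j!$ in arity $j$. So the two images coincide, which proves the first statement.

For the second statement, suppose that $X$ is connected and that $\tilde H_*(X;\mathbb{Z})$ is finitely generated. The reduced homology of $X$ has dimension at most one over every field. So $\tilde H_*(X;\mathbb{Z})$ is torsion-free of rank at most one.

If it is zero, then all $\cO(j)$ are acyclic by Lemma~\ref{lem:LH}. Otherwise the integer $n\geq2$ is the same for all fields. By Lemma~\ref{lem:LH} each $\cO(j)$ has finitely generated total integral homology, so $\Sigma^\infty_+\cO(j)$ is a finite spectrum. Thus $\cO$ is a homology $n$-disks operad over the sphere spectrum.
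\end{proof}

\end{document}
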